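\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Reflectionless measures and Wolff energies]
{Reflectionless measures and Wolff energies for the $s$-Riesz transform when $s>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $s$-Riesz transform in $\R^d$ is known to have no non-zero reflectionless measures
when $0<s<1$ or $d-1<s<d$. We prove that there are none when $1<s<4/3$, in any dimension.
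The proof rests on a lower bound for Riesz transforms in terms of the Wolff energy. This
bound also yields the conjectured characterization of the $L^2(\mu)$ boundedness of the
$s$-Riesz transform by the Wolff energy for every non-integer $s$ such that $s<3$,
$s>d-3$, or $d\le 11$.
\end{abstract}
\maketitle

\section{Introduction and Background}

Let $0<s<d$ and $K^s(x)=x/|x|^{s+1}$ for $x\in\R^d\setminus\{0\}$. The $s$-Riesz transform
of a Radon measure $\mu$ and its truncations are
$$R^s\mu(x)=\int K^s(y-x)\,d\mu(y),\qquad
R^s_\ve\mu(x)=\int_{|y-x|>\ve}K^s(y-x)\,d\mu(y).$$
For positive $\mu$, put $R^s_{\mu,\ve}f=R^s_\ve(f\mu)$. The operator $R^s_\mu$ is called
bounded in $L^2(\mu)$ when
$\|R^s_\mu\|:=\sup_{\ve>0}\|R^s_{\mu,\ve}\|_{L^2(\mu)\to L^2(\mu)}$ is finite. Densities
and Wolff energies are denoted by
$$\theta^t_\mu(x,r)=\frac{\mu(B(x,r))}{r^t},\qquad
\WW_t(\mu)=\int\!\!\int_0^\infty\theta^t_\mu(x,r)^2\,\frac{dr}r\,d\mu(x).$$

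For non-integer $s$, it is conjectured that $R^s_\mu$ is unbounded whenever
$\mu=\HH^s|_E$ with $0<\HH^s(E)<\infty$. The sharp form of the conjecture says that, if
$\mu$ has no atoms, then $R^s_\mu$ is bounded in $L^2(\mu)$ if and only if
\begin{equation}\label{wolff}
\WW_s(\mu|_Q)\le C\mu(Q)\qquad\text{for all cubes $Q\subset\R^d$.}
\end{equation}
Condition \eqref{wolff} is known to be sufficient for every $s$ (see \cite{MPV} and
\cite[Section 1]{JNRT}). For $0<s<1$, the first conjecture was proved by Prat \cite{Prat}
and the sharp one by Mateu, Prat and Verdera \cite{MPV}. Both proofs use Melnikov's
symmetrization method, that is, the positivity of
\begin{multline*}
p_s(x,y,z)=K^s(y-x)\cdot K^s(z-x)+K^s(x-y)\cdot K^s(z-y)\\+K^s(x-z)\cdot K^s(y-z).
\end{multline*}
This positivity fails as soon as $s>1$, since $p_s(-e,0,e)=2^{1-s}-1$ for a unit vector
$e$. For $d-1<s<d$, where a maximum principle is available instead, the two conjectures
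were proved by Eiderman, Nazarov and Volberg \cite{ENV} and by Jaye, Nazarov, Reguera and
Tolsa \cite{JNRT}, respectively. For the other non-integer $s$, Vihtil\"a \cite{Vi}
excluded measures with positive lower density, and Jaye and Nazarov \cite{JN} obtained a
weaker version of \eqref{wolff}, with a large power of the density in place of the square.

Following \cite{JN}, a positive measure $\mu$ without atoms is called
\emph{reflectionless} for the $s$-Riesz transform if $R^s_\mu$ is bounded in $L^2(\mu)$ and
$\langle R^s\mu,f\rangle_\mu=0$ for every compactly supported Lipschitz function $f$ with
$\int f\,d\mu=0$. The pairing is recalled in \eqref{pairing}. Jaye and Nazarov showed that
the first conjecture holds for any $s$ for which zero is the only reflectionless measure,
and that this is the case when $d-1<s<d$. Prat and Tolsa \cite{PT} showed that it is also
the case when $0<s<1$, using the positivity of $p_s$. To our knowledge, the question has
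remained open for every non-integer $s\in(1,d-1)$. For its integer counterpart, see
\cite[Question 4.10]{To} and \cite{CLL}.

Our main result carries the theorem of Prat and Tolsa past $s=1$.

\begin{theorem}\label{thm1}
Let $d\ge2$ and $1<s<4/3$. Then the only reflectionless measure for the $s$-Riesz transform
in $\R^d$ is the zero measure.
\end{theorem}

The estimates behind this theorem hold whenever
\begin{equation}\label{range}
1<s<d\qquad\text{and}\qquad (s-3)(d-s-3)\le 8.
\end{equation}
The second condition follows from the first if $s\le3$, if $s\ge d-3$, or if $d\le11$.
Theorem \ref{thm1} is obtained by letting $R\to\infty$ in the next result.

\begin{theorem}\label{thm2}
Let $s<d-1$ be a non-integer satisfying \eqref{range}, and let $s\le t<\lceil s\rceil$. If
$\mu$ is reflectionless for the $s$-Riesz transform, then
$$\int_{B(x_0,R)}\mu(B(x,r))^2\,d\mu(x)\le C\,R^{3s}\Bigl(\frac rR\Bigr)^{2t}
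\qquad\text{for $x_0\in\R^d$, $0<r\le R$,}$$
where $C$ depends only on $d$, $s$, $t$ and $\|R^s_\mu\|$.
\end{theorem}

We also prove both conjectures above in the whole range \eqref{range}.

\begin{theorem}\label{thm3}
Let $s$ be a non-integer satisfying \eqref{range}, and let $\mu$ be a positive Radon
measure without atoms. If $R^s_\mu$ is bounded in $L^2(\mu)$, then \eqref{wolff} holds. In
particular, $R^s_\mu$ is unbounded if $\mu=\HH^s|_E$ and $0<\HH^s(E)<\infty$.
\end{theorem}

Together with \cite{MPV}, this settles the sharp conjecture completely in dimensions
$d\le11$. We do not settle it when \eqref{range} fails, nor do we decide whether non-zero
reflectionless measures exist for non-integer $s\in[4/3,d-1)$. A version of Theorem
\ref{thm3} for integer $s$ is given in Section \ref{sec5}.

The idea of the proofs is to replace pointwise positivity by positive definiteness. After
adding an antisymmetric term, whose integral vanishes, we write $\int|R^s\nu|^2d\nu$ as the
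$\nu$-integral over $z$ of a quadratic form in $\nu$. This form is non-negative, and it
measures how far $\nu$ is from being homogeneous about $z$. For $s=d-1$ it is the square
term in Weiss's monotonicity formula \cite{We}. In general we diagonalize it by the Mellin
transform, in the spirit of the weighted positivity results of Maz'ya and Eilertsen (see
\cite{Ei}). That homogeneity about all points of the support forces an integer dimension
goes back to Marstrand. Square function versions of this principle are due to Chousionis,
Prat and Tolsa \cite{CPT} and to Jaye, Nazarov and Tolsa \cite{JNT}. We prove the version
we need by means of Gaussian moments, a tool familiar from the work of Preiss \cite{Pre}.
To reach exponents $t>s$, we pair $R^s\nu$ with the more singular transform $R^{2t-s}\nu$.

\section{Preliminary results}

From now on measures are positive, balls are open, and $\|\nu\|=\nu(\R^d)$. If $\mu$ has no
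atoms and $R^s_\mu$ is bounded in $L^2(\mu)$, then
\begin{equation}\label{growth}
\mu(B(x,r))\le c_0\,r^s\qquad\text{for all $x\in\R^d$, $r>0$,}
\end{equation}
with $c_0\lesssim\|R^s_\mu\|$; see \cite[Proposition 1.4, p.~56]{Da}. By antisymmetry and
\eqref{growth}, $\int g\,R^s_{\mu,\ve}f\,d\mu$ converges as $\ve\to0$ for compactly
supported Lipschitz $f,g$. Hence $R^s_{\mu,\ve}f$ has a weak limit $R^s_\mu f$ for every
$f\in L^2(\mu)$. If $f$ is Lipschitz, has $\mu$-mean zero and is compactly supported in a
ball $B$ centered at $0$, then
\begin{equation}\label{pairing}
\begin{gathered}
\langle R^s\mu,f\rangle_\mu=\int(R^s_\mu\chi_B+h_B)\,f\,d\mu,\\
\text{where}\quad h_B(x)=\int_{B^c}\bigl(K^s(y-x)-K^s(y)\bigr)\,d\mu(y).
\end{gathered}
\end{equation}

In this section and the next, $s$ is any number satisfying \eqref{range}, possibly an
integer, and
\begin{equation}\label{param}
0\le\delta<1,\quad \sigma=s+2\delta<d,\quad t=s+\delta,\quad\kappa=1-\delta,\quad
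\lambda=\sigma-1.
\end{equation}
Thus $\lambda+\kappa=t$ and $t+\kappa=s+1$. The constants in $\lesssim$ depend only on $d$
and $s$. It will be important that they do not depend on $\delta$.

Let $Y$ be a spherical harmonic of degree $\ell$, extended to $\R^d\setminus\{0\}$ as a
homogeneous function of degree zero. For $-\lambda<\re\zeta<0$ we have the classical
identity
\begin{equation}\label{classical}
\int\frac{Y(x)\,|x|^{-\zeta-d}}{|x-y|^\lambda}\,dx
=m_\ell(\zeta)\,Y(y)\,|y|^{-\zeta-\lambda},
\end{equation}
where the integral converges absolutely and
$$m_\ell(\zeta)=\frac{\pi^{d/2}\,\Gamma(\frac{d-\lambda}2)}{\Gamma(\frac\lambda2)}\;
\frac{\Gamma(\frac{\ell-\zeta}2)\,\Gamma(\frac{\ell+\lambda+\zeta}2)}
{\Gamma(\frac{\ell+d-\lambda-\zeta}2)\,\Gamma(\frac{\ell+d+\zeta}2)}.$$
It follows from the fact that, for $0<\re a<d$, the Fourier transform of $Y(x)|x|^{-a}$ is
$i^{-\ell}\pi^{a-d/2}\,\Gamma(\frac{\ell+d-a}2)\,\Gamma(\frac{\ell+a}2)^{-1}\,
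Y(\xi)|\xi|^{a-d}$; see \cite[Chapter IV, Theorem 4.1]{SW}. The second condition in
\eqref{range} is needed only for the following lemma.

\begin{lemma}\label{symbol}
For all $\ell\ge0$ and all real $\xi\ne0$,
$$\xi\,\im m_\ell(\kappa+i\xi)\gtrsim\frac{\xi^2}{(1+\ell+|\xi|)^{d+5}}.$$
\end{lemma}

\begin{proof}
Both sides are even in $\xi$, so assume that $\eta=\xi/2>0$. Put $T=1+\ell+\eta$ and
$$b=\frac{\ell-\kappa}2\ge-\frac12,\qquad p=\frac{s+1}2>1,\qquad
q=\frac{d-\lambda}2\in\Bigl(\frac12,\frac d2\Bigr).$$
Up to a positive factor comparable to $1$, $m_\ell(\kappa+i\xi)$ equals
$$\frac{\Gamma(b-i\eta)}{\Gamma(b+q-i\eta)}\cdot
\frac{\Gamma(b+p+i\eta)}{\Gamma(b+p+q+i\eta)}.$$
The modulus of this number is $\gtrsim T^{-2q}\ge T^{-d}$. For large $T$ this is Stirling's
formula. For bounded $T$ it holds because $1/\Gamma$ is entire and
$b+q\ge(d-t)/2\ge(d-s)/4$.

Let $G(x)=\im\log\Gamma(x+i\eta)$ for $x\in\R$, with the usual branch of $\log\Gamma$. An
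argument of $m_\ell(\kappa+i\xi)$ is
$$\Phi=G(b+p)+G(b+q)-G(b)-G(b+p+q),$$
and it suffices to show that both $\Phi$ and $\pi-\Phi$ are $\gtrsim\eta\,T^{-5}$.

The series for $\Gamma'/\Gamma$ gives $G'(x)=\sum_{j\ge0}a(x+j)$, with
$a(x)=\eta/(x^2+\eta^2)$. In particular, $G$ is increasing. For $x\ge-1/2$ we have
$2x+p\ge p-1>0$, so
$$a(x)-a(x+p)=\frac{\eta\,p\,(2x+p)}{(x^2+\eta^2)((x+p)^2+\eta^2)}>0.$$
Keeping only the term $j=0$, we obtain
$$\Phi=\int_b^{b+q}\bigl(G'(x)-G'(x+p)\bigr)\,dx\gtrsim\eta\,T^{-4}.$$

Next, $G(x+1)-G(x)=\arg(x+i\eta)$ is decreasing in $x$. Hence
$$G(b+2)-G(b)\le\arg(-\tfrac12+i\eta)+\arg(\tfrac12+i\eta)=\pi,$$
and so
$$\pi-\Phi\ge\Psi:=G(b+2)+G(b+p+q)-G(b+p)-G(b+q).$$
If $p\le2$, then $\Psi\ge G(b+p+q)-G(b+q)\gtrsim\eta\,T^{-2}$ and we are done.

Suppose that $p>2$. By \eqref{range}, $4(p-2)(q-2)=(s-3)(d-\sigma-3)\le8$. Put
$y_0=b+\frac32\ge1$, $y_1=b+p-\frac12$ and $\Lambda=1+q/y_1$. Then
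$$y_1\Bigl(\Lambda y_0-\bigl(b+q-\tfrac12\bigr)\Bigr)=2b+3-(p-2)(q-2)\ge0,$$
so $G(b+q)\le G(\Lambda y_0+\frac12)$. With $g(y)=y\,G'(y+\frac12)$, this gives
\begin{equation}\label{psi}
\Psi\ge\int_1^\Lambda\bigl(g(vy_1)-g(vy_0)\bigr)\,\frac{dv}v.
\end{equation}
The even probability density $w(v)=\frac\pi2\cosh^{-2}(\pi v)$ satisfies
$\int\cos(xv)\,w(v)\,dv=x/(2\sinh\frac x2)$. Therefore, for $y>0$,
$$G'(y+\tfrac12)=\int_0^\infty e^{-yx}\,\frac{\sin(\eta x)}{2\sinh\frac x2}\,dx
=\int_\R\arctan\Bigl(\frac{v+\eta}y\Bigr)\,w(v)\,dv.$$
The function $k(x)=\arctan x-x/(1+x^2)$ is odd, and $k'(x)=2x^2/(1+x^2)^2\ge0$. Thus, for
$y\ge1$,
$$g'(y)=\int_\R\Bigl[k\Bigl(\frac{v+\eta}y\Bigr)-k\Bigl(\frac vy\Bigr)\Bigr]w(v)\,dv
\gtrsim\frac{\min(\eta,1)}{y^3},$$
as one sees by integrating only over $1\le v\le2$. Since $y_1-y_0=p-2$,
$\Lambda y_1\lesssim T$ and $\log\Lambda\gtrsim T^{-1}$, \eqref{psi} yields
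$\Psi\gtrsim\min(\eta,1)\,T^{-4}\ge\eta\,T^{-5}$.
\end{proof}

Let $\nu\neq0$ be a compactly supported Radon measure. For $w,z\in\R^d$ and $r>0$, set
$$u(w,r)=\frac1{r^t}\int e^{-|y-w|^2/(2r^2)}\,d\nu(y),\qquad
D_z(w,r)=(w-z)\cdot\nabla_wu+r\,\partial_ru.$$
The function $D_z$ measures the failure of $\nu$ to be $t$-homogeneous about $z$. Consider
the probability measure
$$dP_{w,r}(z)=\frac{e^{-|z-w|^2/(2r^2)}}{r^t\,u(w,r)}\,d\nu(z)$$
and the quantity
$$H(w,r)=\frac1{u(w,r)^2}\int\bigl(|D_z(w,r)|^2+r^2|\nabla_wD_z(w,r)|^2\bigr)\,dP_{w,r}(z).$$
Let $\Sigma=\Sigma(w,r)$ be the covariance matrix of $z/r$ under $P_{w,r}$, and let
$\alpha_1\ge\dots\ge\alpha_d\ge0$ be its eigenvalues.

\begin{lemma}\label{gauss}
For all $w$ and $r$ we have $H(w,r)\gtrsim\dist(t,\Z)^2$. If $t$ is an integer, then
$H(w,r)\gtrsim\sum_{i>t}\alpha_i$.
\end{lemma}

\begin{proof}
We may assume that $(w,r)=(0,1)$. Let $\bar z$ be the mean of $P_{0,1}$. Differentiation
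under the integral sign gives
$$\nabla u=u\,\bar z,\qquad\nabla^2u=u\,(\Sigma-I+\bar z\otimes\bar z),\qquad
\partial_ru=u\,(\tr\Sigma+|\bar z|^2-t).$$
Thus $D_z/u=\tr\Sigma-t-(z-\bar z)\cdot\bar z$, while $\nabla_wD_z$ is the sum of
$-(\nabla^2u)z$ and a vector independent of $z$. Consequently
\begin{equation}\label{Hlow}
H\ge(\tr\Sigma-t)^2+|\Sigma^{1/2}\bar z|^2
+\|\Sigma^{1/2}(\Sigma-I+\bar z\otimes\bar z)\|^2,
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm. We claim that, if $H\le1$, then
\begin{equation}\label{proj}
\sum_i\alpha_i(1-\alpha_i)^2=\|\Sigma^{1/2}(\Sigma-I)\|^2\lesssim H.
\end{equation}
For $|\bar z|\le1$ this follows from \eqref{Hlow} and the triangle inequality. Let
$|\bar z|>1$. For unit vectors $e\perp\bar z$, \eqref{Hlow} gives
$|\Sigma^{1/2}(\Sigma-I)e|^2\le H$. For $e=\bar z/|\bar z|$, since $\tr\Sigma\le d+1$,
$$|\Sigma^{1/2}(\Sigma-I)e|^2=|(\Sigma-I)\Sigma^{1/2}e|^2
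\lesssim|\Sigma^{1/2}\bar z|^2\le H.$$
This proves \eqref{proj}.

As $\dist(\alpha,\{0,1\})^2\le2\alpha(1-\alpha)^2$ for $\alpha\ge0$, when $H\le1$ each
$\alpha_i$ is within $CH^{1/2}$ of $\{0,1\}$, and their sum is within $H^{1/2}$ of $t$. This
gives the first assertion, which is trivial when $H>1$.

Let $t$ be an integer. If $H$ is smaller than a suitable constant $c(d)>0$, then exactly $t$
eigenvalues exceed $1/2$. The others satisfy $\alpha_i\le4\alpha_i(1-\alpha_i)^2$, and we
apply \eqref{proj}. If $H\ge c(d)$, then $\tr\Sigma\le t+H^{1/2}\lesssim H$.
\end{proof}

\section{The main Lemma}

\begin{mlemma}\label{main}
Assume \eqref{range} and \eqref{param}. Let $d\nu=\rho\,dx$, where
$\rho\in C_c^\infty(\R^d)$ is non-negative and not identically zero. Then
\begin{equation}\label{eqmain}
\int R^s\nu\cdot R^\sigma\nu\,d\nu
\gtrsim\int_0^\infty\!\!\int u^3H\,r^{t-d}\,dw\,\frac{dr}r
\gtrsim\dist(t,\Z)^2\,\WW_t(\nu).
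\end{equation}
\end{mlemma}

\begin{proof}
We have $u(w,r)\gtrsim\theta^t_\nu(x,r)$ for $w\in B(x,r)$. Hence
\begin{equation}\label{ucube}
r^{t-d}\!\int u^3\,dw=\iint u(w,r)^2e^{-|x-w|^2/(2r^2)}\,\frac{dw}{r^d}\,d\nu(x)
\gtrsim\int\theta^t_\nu(x,r)^2\,d\nu(x),
\end{equation}
and the second inequality follows from Lemma \ref{gauss}. We prove the first one in three
steps.

\medskip\noindent\emph{Step 1: symmetrization.}
Let $U(x)=\int|x-y|^{-\lambda}d\nu(y)$. This function is smooth,
$\nabla U=\lambda R^\sigma\nu$, and both $U$ and $x\cdot\nabla U$ are $O(|x|^{-\lambda})$ at
infinity. Define
$$V_z(x)=\kappa\bigl(U(x)-U(z)\bigr)-(x-z)\cdot\nabla U(x),\qquad
S(z)=\int\frac{V_z(x)}{|x-z|^{s+1}}\,d\nu(x).$$
Each of the two terms of $V_z(x)$ is $O(|x-z|)$ and $s<d$, so we may integrate them
separately with respect to $d\nu(x)\,d\nu(z)$. The first is antisymmetric in $(x,z)$ and
contributes nothing. In the second we integrate first in $z$. The result is
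\begin{equation}\label{sym}
\int S(z)\,d\nu(z)=\lambda\int R^s\nu\cdot R^\sigma\nu\,d\nu.
\end{equation}

\medskip\noindent\emph{Step 2: positivity of $S(z)$.}
By translation, assume that $z=0$. Let $Y$ run over a real orthonormal basis of
$L^2(S^{d-1})$ formed by spherical harmonics, and let $\ell$ be the degree of $Y$. Write
$$M_YF(\zeta)=\int F(x)\,Y(x)\,|x|^{-\zeta-d}\,dx,\qquad
A_Y(\zeta)=\int Y(y)\,|y|^{-\zeta-\lambda}\,d\nu(y).$$
The function $A_Y$ is holomorphic for $\re\zeta<d-\lambda$, and $d-\lambda>1$. For
$-\lambda<\re\zeta<0$, integration by parts, Fubini's theorem and \eqref{classical} give
$$M_Y(x\cdot\nabla U)(\zeta)=\zeta\,M_YU(\zeta)=\zeta\,m_\ell(\zeta)A_Y(\zeta).$$
The first and last expressions are holomorphic for $-\lambda<\re\zeta<1$, so they agree in
this larger strip. For $0<\re\zeta<1$, integration by parts gives instead
$M_Y(x\cdot\nabla U)=\zeta M_Y(U-U(0))$. Therefore
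$$M_YV_0(\zeta)=(\kappa-\zeta)\,m_\ell(\zeta)A_Y(\zeta),\qquad 0<\re\zeta<1.$$
If $\kappa=1$, then $V_0(x)=O(|x|^2)$, and this formula extends by continuity to
$\re\zeta=1$, $\zeta\ne1$. So in all cases it holds at $\zeta=\kappa+i\xi$ for $\xi\ne0$.

Since $t+\kappa=s+1$, $S(0)$ is the scalar product of $|x|^{-\kappa}V_0$ and $|x|^{d-t}\rho$
in $L^2(|x|^{-d}dx)$, and both functions belong to this space. Expand them in spherical
harmonics and take the Fourier transform in $\log|x|$. The resulting coefficients are
$M_YV_0(\kappa+i\xi)$ and, because $\lambda+\kappa=t$, $A_Y(\kappa+i\xi)$. By Plancherel's
theorem,
$$S(0)=\frac1{2\pi}\sum_Y\int_\R(-i\xi)\,m_\ell(\kappa+i\xi)\,|A_Y(\kappa+i\xi)|^2\,d\xi.$$
Taking real parts and applying Lemma \ref{symbol}, we obtain
\begin{equation}\label{Slow}
S(0)\gtrsim\sum_Y\int_\R\frac{\xi^2\,|A_Y(\kappa+i\xi)|^2}{(1+\ell+|\xi|)^{d+5}}\,d\xi.
\end{equation}

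\medskip\noindent\emph{Step 3: from $S$ to $H$.}
For a Schwartz function $\phi$, let $\Theta(r)=r^{-t}\int\phi(y/r)\,d\nu(y)$ and
$$\phi_\xi(\omega)=\int_0^\infty\phi(r\omega)\,r^{t+i\xi}\,\frac{dr}r
=\sum_Yc_Y(\xi)\,Y(\omega),\qquad\omega\in S^{d-1}.$$
By Fubini's theorem,
$$\int_0^\infty\Theta(r)\,r^{-i\xi}\,\frac{dr}r
=\int|y|^{-t-i\xi}\,\phi_\xi\Bigl(\frac y{|y|}\Bigr)\,d\nu(y)
=\sum_Yc_Y(\xi)\,A_Y(\kappa+i\xi).$$
We have $\|\phi_\xi\|_\infty\lesssim\sup_y(1+|y|)^{d+1}|\phi(y)|$. Applying $y\cdot\nabla$
to $\phi$ multiplies $c_Y(\xi)$ by $-(t+i\xi)$, and applying
$\sum_{i<j}(y_i\partial_j-y_j\partial_i)^2$ multiplies it by $-\ell(\ell+d-2)$. Hence there
is a Schwartz seminorm $\|\cdot\|_*$, depending only on $d$, such that
$$\sup_{\xi\in\R}\,\sum_Y(1+\ell+|\xi|)^{d+5}\,|c_Y(\xi)|^2\lesssim\|\phi\|_*^2.$$
By Plancherel, Cauchy--Schwarz and \eqref{Slow},
\begin{equation}\label{sq}
\int_0^\infty|r\,\Theta'(r)|^2\,\frac{dr}r\lesssim\|\phi\|_*^2\,S(0).
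\end{equation}

Return now to a general center $z$. For $\phi(y)=e^{-|y-v|^2/2}$ we have
$\Theta(r)=u(z+rv,r)$, and so $r\Theta'(r)=D_z(z+rv,r)$. Replacing $\phi$ by
$\partial_{v_j}\phi$, we get $r\Theta'(r)=r(\partial_{w_j}D_z)(z+rv,r)$. The seminorms of
these test functions grow polynomially in $v$. So we can integrate \eqref{sq} against
$e^{-|v|^2/2}dv$ and put $w=z+rv$, which gives
$$\int_0^\infty\!\!\int\bigl(|D_z|^2+r^2|\nabla_wD_z|^2\bigr)\,e^{-|z-w|^2/(2r^2)}\,
\frac{dw}{r^d}\,\frac{dr}r\lesssim S(z).$$
Integrating with respect to $d\nu(z)$ and using \eqref{sym}, we get the first inequality in
\eqref{eqmain}.
\end{proof}

We will apply the Main Lemma to mollified measures. Fix a radial function
$0\le\varphi\in C_c^\infty(B(0,1))$ with integral $1$, and write
$\varphi_\ve=\ve^{-d}\varphi(\cdot/\ve)$ and $\nu_\ve=\varphi_\ve*\nu$. If
$|x-x'|\le\ve\le r$, then $\nu_\ve(B(x',3r))\ge\nu(B(x,r))$. Thus, for every compactly
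supported Radon measure $\nu$,
\begin{equation}\label{moll}
\dist(t,\Z)^2\int_\ve^\infty\!\!\int\theta^t_\nu(x,r)^2\,d\nu(x)\,\frac{dr}r
\lesssim\int R^s\nu_\ve\cdot R^\sigma\nu_\ve\,d\nu_\ve.
\end{equation}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Let $s$ be as in Theorem \ref{thm2}, and put $n=\lceil s\rceil\le d-1$ and
$\gamma=s+1-n\in(0,1)$. For $t\in[s,n)$, the numbers $\delta=t-s$ and $\sigma=2t-s$ satisfy
$$0\le\delta<1-\gamma,\qquad\sigma<d-\gamma,$$
so \eqref{param} holds.

Let $\MM$ be the class of reflectionless measures with $\|R^s_\mu\|\le1$ which satisfy
\eqref{growth} with $c_0=1$. It contains a positive multiple of each reflectionless measure,
and it is invariant under $\mu\mapsto R^{-s}\mu(x_0+R\,\cdot)$. Call $\tau\in[s,n)$
\emph{admissible} if there is a constant $C_\tau$ such that
$$\int_{B(0,1)}\mu(B(x,r))^2\,d\mu(x)\le C_\tau\,r^{2\tau}
\qquad\text{for all $\mu\in\MM$ and $0<r\le1$.}$$
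Clearly $s$ is admissible, and by scaling Theorem \ref{thm2} says that every $t\in[s,n)$ is
admissible. Below, $C_\tau$ denotes varying constants that depend only on $d$, $s$ and
$\tau$.

Fix a $1$-Lipschitz function $\psi$ with $\chi_{B(0,2)}\le\psi\le\chi_{B(0,3)}$. In the rest
of this section $\mu\in\MM$ and $\nu=\psi\mu$, and we may assume that $\nu\ne0$. If $\tau$
is admissible, then, covering $B(0,3)$ by unit balls and using $\|\nu\|\le3^s$, we get
\begin{equation}\label{apriori}
\int\nu(B(x,r))^2\,d\nu(x)\le C_\tau\min(r,1)^{2\tau}\qquad\text{for all $r>0$.}
\end{equation}
The reflectionless property enters only through the next lemma, which says that $R^s\nu$
coincides $\nu$-a.e.\ with a H\"older function.

\begin{lemma}\label{holder}
There is a function $F:B(0,3)\to\R^d$ with
$$|F(x)-F(x')|\lesssim\|\nu\|^{-1/2}\,|x-x'|^{1-\gamma/2}$$
such that, for every Lipschitz vector field $X$,
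\begin{equation}\label{weak}
\frac12\iint K^s(y-x)\cdot\bigl(X(x)-X(y)\bigr)\,d\nu(x)\,d\nu(y)=\int F\cdot X\,d\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=B(0,4)$. By \eqref{pairing}, there is $c\in\R^d$ such that $R^s_\mu\chi_B=c-h_B$
$\mu$-a.e.\ in $B(0,3)$. In this ball $|h_B|+|\nabla h_B|\lesssim1$, by \eqref{growth}.
Since $\|R^s_\mu\chi_B\|_{L^2(\mu)}\lesssim1$ and $\|\nu\|\le\mu(B(0,3))\lesssim1$, it
follows that $1+|c|\lesssim\|\nu\|^{-1/2}$. Put
$k(x,y)=K^s(y-x)(\psi(y)-\psi(x))$ and
$$F(x)=\psi(x)\bigl(c-h_B(x)\bigr)+\int_Bk(x,y)\,d\mu(y).$$
Then $R^s_\mu\psi=F$ $\mu$-a.e.\ in $B(0,3)$. By antisymmetry, the left side of \eqref{weak}
equals $\lim_{\ve\to0}\int R^s_{\mu,\ve}\psi\cdot X\,d\nu$, which proves \eqref{weak}.

The first term of $F$ has Lipschitz constant $\lesssim\|\nu\|^{-1/2}$. For the second, note
that $|k(x,y)|\le|x-y|^{1-s}$, and that $|k(x,y)-k(x',y)|\lesssim|x-x'|\,|x-y|^{-s}$ when
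$|x-y|>2|x-x'|$. By \eqref{growth}, its increment is at most
$C|x-x'|\log(12/|x-x'|)\lesssim|x-x'|^{1-\gamma/2}$.
\end{proof}

Set $\Omega(r)=\min(r,1/r)^\gamma$ and $e_t(r)=\int\theta^t_\nu(x,r)^2\,d\nu(x)$.

\begin{lemma}\label{trunc}
Let $\tau$ be admissible, and let $t<n$ satisfy $\tau\le t\le\tau+\gamma/4$. Then, for all
$\ve>0$,
$$\dist(t,\Z)^2\int_\ve^\infty e_t(r)\,\frac{dr}r
\le C_\tau+C\int_0^\infty e_t(r)\,\Omega\Bigl(\frac r\ve\Bigr)\,\frac{dr}r,$$
where $C$ depends only on $d$ and $s$.
\end{lemma}

\begin{proof}
We estimate the right side of \eqref{moll}. For $a\in\{s,\sigma\}$, let
\begin{gather*}
X^a=R^a\nu_\ve,\qquad\wt X^a=\varphi_\ve*X^a,\qquad\wt K^a=\varphi_\ve*\varphi_\ve*K^a,\\
L_a(x)=\int\frac{d\nu(y)}{(\ve+|x-y|)^{a+1}},\qquad
N(x)=\int\frac{\ve^2\,|x-y|^{1-s}}{(\ve+|x-y|)^2}\,d\nu(y).
\end{gather*}
Thus $\wt X^a(x)=\int\wt K^a(y-x)\,d\nu(y)$ and $\ve^2L_s\le N$. The kernels
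$\varphi_\ve*K^a$ and $\wt K^a$ are odd. Since $a<d-\gamma$, they are bounded by
$C(\ve+|x|)^{-a}$, and their gradients by $C(\ve+|x|)^{-a-1}$. It follows that the
oscillation of $X^a$ on $B(x,\ve)$ is $\lesssim\ve L_a(x)$. Also,
$$|\wt K^\sigma(z-x)-\wt K^\sigma(z-y)|
\lesssim\frac{|x-y|}{(\ve+\min(|z-x|,|z-y|))^{\sigma+1}};$$
here we use the gradient bound if $2|x-y|\le\ve+\min(|z-x|,|z-y|)$, and the size bound
otherwise. Hence
\begin{equation}\label{lip}
|\wt X^\sigma(x)-\wt X^\sigma(y)|\lesssim|x-y|\,\bigl(L_\sigma(x)+L_\sigma(y)\bigr).
\end{equation}
Finally, by the size bound for $|x|\le4\ve$, and by Taylor's formula and the evenness of
$\varphi*\varphi$ for $|x|>4\ve$,
\begin{equation}\label{diff}
|\wt K^s(x)-K^s(x)|\lesssim\frac{\ve^2\,|x|^{-s}}{(\ve+|x|)^2}.
\end{equation}

The difference between $\varphi_\ve*(X^s\cdot X^\sigma)(x)$ and
$\wt X^s(x)\cdot\wt X^\sigma(x)$ is at most the product of the oscillations of $X^s$ and
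$X^\sigma$ on $B(x,\ve)$. Therefore
$$\Bigl|\int X^s\cdot X^\sigma\,d\nu_\ve-\int\wt X^s\cdot\wt X^\sigma\,d\nu\Bigr|
\lesssim\int NL_\sigma\,d\nu.$$
By antisymmetry,
$$\int\wt X^s\cdot\wt X^\sigma\,d\nu
=\frac12\iint\wt K^s(y-x)\cdot\bigl(\wt X^\sigma(x)-\wt X^\sigma(y)\bigr)\,d\nu(x)\,d\nu(y).$$
By \eqref{lip} and \eqref{diff}, replacing $\wt K^s$ by $K^s$ here produces an error
$\lesssim\int NL_\sigma\,d\nu$. So \eqref{weak} gives
\begin{equation}\label{twoterms}
\int R^s\nu_\ve\cdot R^\sigma\nu_\ve\,d\nu_\ve
\le\int F\cdot\wt X^\sigma\,d\nu+C\int NL_\sigma\,d\nu.
\end{equation}

For the first term we use antisymmetry, Lemma \ref{holder}, Cauchy--Schwarz and
\eqref{apriori}:
\begin{align*}
\Bigl|\int F\cdot\wt X^\sigma\,d\nu\Bigr|
&\lesssim\iint\frac{|F(x)-F(y)|}{|x-y|^\sigma}\,d\nu(x)\,d\nu(y)\\
&\lesssim\|\nu\|^{-1/2}\int_0^{12}r^{1-\gamma/2-\sigma}\int\nu(B(x,r))\,d\nu(x)\,\frac{dr}r\\
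&\le C_\tau\int_0^{12}r^{1-\gamma/2-\sigma+\tau}\,\frac{dr}r\le C_\tau,
\end{align*}
because the last exponent equals $1-\gamma/2-\delta-(t-\tau)\ge\gamma/4$.

For the second term, writing $N$ and $L_\sigma$ in terms of the masses of balls, we find
\begin{align*}
N(x)&\lesssim\int_0^\infty\theta^t_\nu(x,r)\,\frac{\ve^2r^{1+\delta}}{(\ve+r)^2}\,\frac{dr}r
\le\ve^{1+\delta}\int_0^\infty\theta^t_\nu(x,r)\,\Omega\Bigl(\frac r\ve\Bigr)\,\frac{dr}r,\\
L_\sigma(x)&\lesssim\int_0^\infty\theta^t_\nu(x,r)\,\frac{r^t}{(\ve+r)^{\sigma+1}}\,\frac{dr}r
\le\ve^{-1-\delta}\int_0^\infty\theta^t_\nu(x,r)\,\Omega\Bigl(\frac r\ve\Bigr)\,\frac{dr}r.
\end{align*}
Here we used that $1-\delta$, $1+\delta$ and $t$ all exceed $\gamma$. By Cauchy--Schwarz,
$\int NL_\sigma\,d\nu\lesssim\int_0^\infty e_t(r)\,\Omega(r/\ve)\,dr/r$. The lemma now
follows from \eqref{moll} and \eqref{twoterms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
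Fix $t_0\in(s,n)$. On $[s,t_0]$ the function $\dist(t,\Z)$ is bounded below. So, for $\tau$
and $t\le t_0$ as in Lemma \ref{trunc},
\begin{equation}\label{boot}
\int_\ve^\infty e_t(r)\,\frac{dr}r
\le A_\tau+A\int_0^\infty e_t(r)\,\Omega\Bigl(\frac r\ve\Bigr)\,\frac{dr}r,
\end{equation}
where $A\ge1$ depends only on $d$, $s$ and $t_0$, and $A_\tau$ depends also on $\tau$. Put
$a=\gamma/(6A)$. We claim that if $\tau\le t_0$ is admissible, then so is
$t=\min(\tau+a/4,t_0)$. Since $a$ does not depend on $\tau$, finitely many applications of
the claim lead from $s$ to $t_0$.

For $\ve_0>0$, let
$$J=\int_0^\infty e_t(r)\,\min(r,\ve_0)^a\,\frac{dr}r.$$
This is finite by \eqref{apriori}, because $2(t-\tau)<a$. As $a\le\gamma/2$, we have
$$\int_0^{\ve_0}\ve^a\,\Omega\Bigl(\frac r\ve\Bigr)\,\frac{d\ve}\ve
\le\frac3\gamma\,\min(r,\ve_0)^a.$$
Multiplying \eqref{boot} by $a\,\ve^{a-1}$ and integrating over $0<\ve<\ve_0$, we get
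$J\le A_\tau\ve_0^a+J/2$. Hence
$$\int_{\ve_0}^\infty e_t(r)\,\frac{dr}r\le\ve_0^{-a}J\le2A_\tau
\qquad\text{for all $\ve_0>0$.}$$
Since $r^{2t}e_t(r)$ is non-decreasing, this implies that $e_t(r)\lesssim A_\tau$ for all
$r>0$. The measures $\nu$ and $\mu$ agree on $B(0,2)$, so $t$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A reflectionless measure in $\R^2$ remains reflectionless when $\R^2$ is regarded as a plane
in $\R^3$. So we may assume that $d\ge3$. Then $s<d-1$, \eqref{range} holds, and
$\lceil s\rceil=2$. Since $s<4/3$, we can choose $t\in(3s/2,2)$. If $\mu$ is reflectionless,
Theorem \ref{thm2} gives
$$\int_{B(0,R)}\mu(B(x,1))^2\,d\mu(x)\le C\,R^{3s-2t}\longrightarrow0
\qquad\text{as $R\to\infty$.}$$
The integrand is positive on the support of $\mu$, and therefore $\mu=0$.
\end{proof}

\section{Consequences for measures with bounded Riesz transform}\label{sec5}

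In this section $\delta=0$, so that $\sigma=t=s$. Let $\nu$ be compactly supported and
satisfy \eqref{growth}. For $|x-x'|\le\ve$,
$$\bigl|\varphi_\ve*K^s(y-x')-K^s(y-x)\,\chi_{\{|y-x|>\ve\}}\bigr|
\lesssim\frac\ve{(\ve+|y-x|)^{s+1}}.$$
Hence $|R^s\nu_\ve(x')-R^s_\ve\nu(x)|\lesssim c_0$, and
\begin{equation}\label{l2}
\int|R^s\nu_\ve|^2\,d\nu_\ve\lesssim\int|R^s_\ve\nu|^2\,d\nu+c_0^2\,\|\nu\|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply \eqref{moll} and \eqref{l2} to $\nu=\mu|_Q$ and let $\ve\to0$. This gives
$$\dist(s,\Z)^2\,\WW_s(\mu|_Q)\lesssim\|R^s_\mu\|^2\,\mu(Q),$$
which is \eqref{wolff}. It follows that $\int_0^1\theta^s_\mu(x,r)^2\,dr/r<\infty$, and hence
$\theta^s_\mu(x,r)\to0$ as $r\to0$, for $\mu$-a.e.\ $x$. This is impossible for
$\mu=\HH^s|_E$ with $0<\HH^s(E)<\infty$, since that measure has positive upper density
almost everywhere.
\end{proof}

When $s=n$ is an integer, the Main Lemma controls flatness instead of density. Let
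$$\beta_\nu(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Bigl(\frac{\dist(y,L)}r\Bigr)^2d\nu(y),$$
where $L$ runs over all affine $n$-planes.

\begin{theorem}\label{thm4}
Let $s=n$ be an integer satisfying \eqref{range}, and let $\nu$ be a compactly supported
measure satisfying \eqref{growth}. Then
$$\int\!\!\int_0^\infty\beta_\nu(x,r)^2\,\theta^n_\nu(x,r)\,\frac{dr}r\,d\nu(x)
\lesssim\liminf_{\ve\to0}\int|R^n_\ve\nu|^2\,d\nu+c_0^2\,\|\nu\|.$$
\end{theorem}

For $n=d-1$ this estimate is due to D\k{a}browski and Tolsa \cite{DT}. For Ahlfors regular
measures and all $2\le n\le d-2$, the recent preprint \cite{OAI} derives uniform
rectifiability from the boundedness of $R^n_\nu$. Theorem \ref{thm4} covers fewer pairs
$(n,d)$, but it requires no lower bound on the measure of balls.

\begin{proof}
Assume that $\nu\ne0$. As $\ve\to0$, the functions $u$ and $\Sigma$ associated with
$\nu_\ve$ converge pointwise to those associated with $\nu$. By the Main Lemma, Lemma
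\ref{gauss}, \eqref{l2} and Fatou's lemma, the integral
$$\int_0^\infty\!\!\int u^3\Bigl(\sum_{i>n}\alpha_i\Bigr)\,r^{n-d}\,dw\,\frac{dr}r,$$
formed with $\nu$, is bounded by a constant times the right side of the desired inequality.
For $w\in B(x,r)$ we have $u(w,r)\gtrsim\theta^n_\nu(x,r)$ and
$$u(w,r)\sum_{i>n}\alpha_i
=\inf_L\frac1{r^n}\int\Bigl(\frac{\dist(y,L)}r\Bigr)^2e^{-|y-w|^2/(2r^2)}\,d\nu(y)
\gtrsim\beta_\nu(x,r)^2.$$
We conclude by writing the remaining factor $u$ as an integral with respect to $d\nu(x)$, as
in \eqref{ucube}.
\end{proof}

\end{document}
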